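\documentclass[prd,amsmath,amssymb]{revtex4}

\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\ind}{\mathbf{1}}

\begin{document}

\title{Self-Similarity and Its Anomaly in Burgers Turbulence with Power-Law Forcing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how much of Kolmogorov's self-similarity survives in the stationary state of the Burgers equation when the random force has spectrum $k^{-3h}$, $0<h<1$. We prove that in the inertial range the structure function of order $p$ is comparable to $r^{ph}$ for $p<1/h$, to $r\ln(1/r)$ for $p=1/h$, and to $r$ for $p>1/h$. The constants do not depend on the viscosity or on the ultraviolet cutoff. Positive velocity increments scale normally at all orders, while a drop larger than $s$ has probability comparable to $rs^{-1/h}$. For $h=1/3$ this establishes the bifractal law proposed by Chekhlov and Yakhot.
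\end{abstract}

\maketitle

\section{\label{sec1}Burgers equation}

We consider the equation
\begin{equation}
 u_t+uu_x-\nu u_{xx}=f(t,x),\qquad \nu>0, \label{burgers}
\end{equation}
for a field of period $1$ and zero spatial mean. The force is Gaussian and centered, with
\begin{equation}
 \av{f(t,x)f(t',y)}=\kappa(x-y)\delta(t-t'),\qquad
 \kappa(x)=\sum_{k=1}^{N}d_k\cos 2\pi kx,\qquad
 c_*k^{-3h}\le d_k\le C_*k^{-3h}. \label{force}
\end{equation}
Here $0<h<1$, and $N$ is an arbitrary finite cutoff. Writing $u=\phi_x$, we have the It\^o equation
\begin{equation}
 d\phi=\Bigl(\nu\phi_{xx}-\frac12\phi_x^2\Bigr)dt+dF,\qquad
 F=\sum_{k=1}^N\frac{\sqrt{d_k}}{2\pi k}\bigl[B_k(t)\sin2\pi kx+B_k'(t)\cos 2\pi kx\bigr], \label{potential}
\end{equation}
with independent Brownian motions $B_k,B_k'$. The equation has unique global smooth solutions, and $u$ has a unique stationary law, under which all Sobolev norms have finite moments, Refs.~\onlinecite{sinai,bk}. By uniqueness this law is translation invariant. From now on $u$ is the stationary solution, and
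\begin{equation}
 \delta_ru(x)=u(x+r)-u(x),\qquad S_p(r)=\av{|\delta_ru|^p}.
\end{equation}

The symmetries of (\ref{burgers}) were studied in Ref.~\onlinecite{ivashkevich}. Laine, Ref.~\onlinecite{laine}, argued that at $\nu=0$, under a constraint on $u$, the path integral action has a local scaling symmetry with $h=1/3$, and identified it with Kolmogorov's self-similarity, Ref.~\onlinecite{frisch}. That argument gives no estimate of a correlation function, so it leaves open whether the stationary state has the symmetry. For a fixed smooth force the answer is negative: Boritchev proved that $S_p\asymp r^{\min(p,1)}$ in the inertial range, Refs.~\onlinecite{boritchev,bk}.

For the scale invariant force (\ref{force}) the exponents $\zeta_p$ in $S_p\sim r^{\zeta_p}$ have been disputed. For $h=1/3$ Chekhlov and Yakhot proposed $\zeta_p=\min(p/3,1)$, on numerical and phenomenological grounds, Ref.~\onlinecite{cy}. Hayot and Jayaprakash argued for multiscaling when $h<1/3$, Ref.~\onlinecite{hj}. Mitra, Bec, Pandit and Frisch observed apparent multiscaling at $h=1/3$ and concluded that it is probably an artifact, Ref.~\onlinecite{mitra}. The expected law is $\zeta_p=\min(ph,1)$, Refs.~\onlinecite{bec,taran}, and to our knowledge it has not been proved. The closest rigorous work on rough potentials, Refs.~\onlinecite{dep,opw}, concerns the wandering and the energy of minimizers in related lattice models. We prove the following.

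\medskip
\noindent\textbf{Theorem.} \textit{There are positive constants $c,C$, depending only on $h,c_*,C_*$, with the following properties.}

\noindent\textit{(i) For all $r,s>0$,}
\begin{equation}
 P(\delta_ru>s)\le C\exp(-cs^3/r^{3h}),\qquad P(\delta_ru<-s)\le Crs^{-1/h}. \label{upper}
\end{equation}
\textit{(ii) If $C\max(r^h,\nu/r,N^{-h})\le s\le c$, then}
\begin{equation}
 P(\delta_ru<-s)\ge crs^{-1/h}. \label{lower}
\end{equation}
\textit{(iii) Let $\eta=\max(\nu^{1/(1+h)},1/N)$. For $\eta\le r\le c$ and every $p>0$,}
\begin{equation}
 \av{(\delta_ru)_+^p}\asymp r^{ph},\qquad
 S_p(r)\asymp
 \begin{cases}
  r^{ph}, & p<1/h,\\
  r\ln(1/r), & p=1/h,\\
  r, & p>1/h.
 \end{cases} \label{main}
\end{equation}
\textit{Here $\asymp$ means that the ratio lies between two positive constants, which may also depend on $p$. The upper bounds hold for all $r\le1/2$.}
\medskip

The cubic exponent in (\ref{upper}) is the one predicted in Refs.~\onlinecite{polyakov,gm,boldyrev}.

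We write $z_\pm=\max(\pm z,0)$ and $\|g\|_p=\av{|g|^p}^{1/p}$. For a statistically homogeneous field the expectation may be combined with an average over $x$, so total $x$ derivatives have zero mean. The constants $c,C$ change from line to line and never depend on $\nu$ or $N$.

\section{\label{sec2}Determinant}

This section bounds the positive increments. The Jacobian determinant of the flow $\dot X=v(t,X)$ of a velocity field $v$ is $\exp\int\xi\,dt$, where $\xi=v_x$. It enters the balance of any transported quantity $\Phi$ through
\begin{equation}
 -\int v\Phi_x\,dx=\int\xi\Phi\,dx. \label{jac}
\end{equation}
For a fixed smooth force $\xi_+$ is controlled by Oleinik's estimate, which is the basis of Refs.~\onlinecite{boritchev,bk}. For the force (\ref{force}) that estimate diverges with $N$. We will remove the Fourier shells of the force one at a time, and use an exponential weight that absorbs the term (\ref{jac}).

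We need Oleinik's estimate with explicit constants. Suppose that during a time $\tau$ a solution $v$ is driven by a potential $F$ of the form (\ref{potential}) for which $F_{xx}$ has variance at most $D$ per unit time. Then
\begin{equation}
 d\xi=(\nu\xi_{xx}-v\xi_x-\xi^2)dt+dF_{xx}. \label{xi}
\end{equation}
For $q\ge3$, It\^o's formula and (\ref{jac}) give
\begin{equation}
 \frac{d}{dt}\av{\xi_+^q}\le-(q-1)\av{\xi_+^{q+1}}+\frac{q(q-1)}2D\av{\xi_+^{q-2}},
\end{equation}
the viscous term being nonpositive. By H\"older's inequality, $y=\|\xi_+\|_q$ satisfies $\dot y\le-y^2/4$ whenever $y^3\ge qD$. At the end of the time interval we therefore have, whatever the initial state,
\begin{equation}
 \|\xi_+\|_q\le 4/\tau+(qD)^{1/3}. \label{oleinik}
\end{equation}

Let $\ell_j=2^{-j}$, $j\ge0$, and let $F_j$ be the part of $F$ with $2^{j-1}<k\le2^j$. The variances per unit time of $F_j$ and of $\partial_x^2(F_0+\dots+F_j)$ are at most
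\begin{equation}
 V_j=C\ell_j^{1+3h},\qquad D_j=C\ell_j^{3h-3},
\end{equation}
respectively. Fix $p\ge3$ and an integer $m\ge0$, and put
\begin{equation}
 \tau_j=p^{-1/3}\ell_j^{1-h},\qquad t_m=0,\qquad t_{j+1}=t_j-\tau_j\quad(j\ge m).
\end{equation}
Since $h<1$, we have $|t_j|\le C\tau_m$. For $j\ge m$ let $\phi^j$ be the solution obtained from $\phi$ by switching off each shell $i>j$ at time $t_i$. Thus $\phi^j=\phi$ once $2^j\ge N$. During $[t_{j+1},t_j]$ only the shells $i\le j$ act on $\phi^j$. Since $pD_j=C\tau_j^{-3}$, estimate (\ref{oleinik}) gives
\begin{equation}
 \|\tau_j(\phi^j_{xx}(t_j))_+\|_q\le 4+C(q/p)^{1/3}\quad(q\ge3),
 \qquad\text{hence}\qquad
 \av{\exp(\tau_j\phi^j_{xx}(t_j))}\le C. \label{start}
\end{equation}

For $j>m$ the solutions $\phi^j$ and $\phi^{j-1}$ agree until time $t_j$. We interpolate between them by applying the potential $F_0+\dots+F_{j-1}+\theta F_j$, $0\le\theta\le1$, after that time. Let $v$ be the resulting velocity, $\xi=v_x$, and let $\chi$ be the derivative of the velocity potential with respect to $\theta$. Then
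\begin{equation}
 d\chi=(\nu\chi_{xx}-v\chi_x)dt+dF_j,\qquad\chi(t_j)=0.
\end{equation}
For real $\lambda$ define $\Phi_1=e^{\lambda\chi}$ and $\Phi_2=e^{\lambda\chi+\tau_j\xi}$. Both are convex functions of $(\chi,\xi)$, so viscosity can only decrease their integrals. By (\ref{jac}) and (\ref{xi}), the drift of $\int(\Phi_1+\Phi_2)dx$ is at most
\begin{equation}
 \int\Bigl[(\xi+\lambda^2V_j)\Phi_1+(\xi-\tau_j\xi^2+\lambda^2V_j+\tau_j^2D_j)\Phi_2\Bigr]dx.
\end{equation}
Now $\xi\Phi_1\le\Phi_2/\tau_j$, $\xi-\tau_j\xi^2\le1/(4\tau_j)$ and $\tau_j^2D_j\le C/\tau_j$. Therefore
\[
 e^{-(C/\tau_j+\lambda^2V_j)(t-t_j)}\int(\Phi_1+\Phi_2)dx
\]
is a nonnegative local supermartingale. Its initial mean is bounded by (\ref{start}), so
\begin{equation}
 \av{e^{\lambda\chi(0)}}\le C\exp\bigl[(C/\tau_j+\lambda^2V_j)|t_j|\bigr].
\end{equation}
Optimizing over $\lambda$ gives $P(|\chi(0)|>z)\le C\exp[C|t_j|/\tau_j-z^2/(4V_j|t_j|)]$, and hence
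\begin{equation}
 \|\chi(0)\|_p\le C(V_j\tau_m)^{1/2}(p+\tau_m/\tau_j)^{1/2}
 \le C\tau_m(pV_j/\tau_j)^{1/2}=Cp^{1/3}\ell_m^{1-h}\ell_j^{2h}.
\end{equation}
We integrate over $\theta$ and sum over $j>m$. The sum converges because $h>0$. Together with (\ref{start}) for $j=m$ and $q=p$, this gives at time $0$
\begin{equation}
 \|\phi-\phi^m\|_p\le Cp^{1/3}\ell_m^{1+h},\qquad
 \|(\phi^m_{xx})_+\|_p\le Cp^{1/3}\ell_m^{h-1}. \label{approx}
\end{equation}

Let $\Delta_r\phi(x)=\phi(x+r)+\phi(x-r)-2\phi(x)$. For $r\le1$ choose $m$ with $\ell_{m+1}<r\le\ell_m$. Then (\ref{approx}) yields $\|(\Delta_r\phi)_+\|_p\le Cp^{1/3}r^{1+h}$. With $r_i=2^{-i}r$ we have the telescoping identity
\begin{equation}
 \delta_ru(x)=\sum_{i\ge1}\frac{\Delta_{r_i}\phi(x+r_i)+\Delta_{r_i}\phi(x+r-r_i)}{2r_i},
\end{equation}
so $\|(\delta_ru)_+\|_p\le Cp^{1/3}r^h$.

The same bound holds for the largest rise in an interval,
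\begin{equation}
 \Omega_r(x)=\sup_{x\le y\le z\le x+r}[u(z)-u(y)].
\end{equation}
This follows from Kolmogorov's chaining argument. Up to endpoints, $[y,z]$ is a union of dyadic subintervals of $[x,x+r]$, with at most two from each generation. Hence $\|\Omega_r\|_p\le2\sum_{i\ge0}2^{i/p}\|(\delta_{r_i}u)_+\|_p$, and the series converges uniformly for $p\ge2/h$. Smaller $p$ are covered by H\"older's inequality, and $r>1$ by periodicity. The result of this section is
\begin{equation}
 \|\Omega_r\|_p\le Cp^{1/3}r^h\qquad\text{for all }r>0,\ p\ge1. \label{rise}
\end{equation}
Markov's inequality with $p$ a small multiple of $s^3/r^{3h}$ gives the first bound in (\ref{upper}).

\section{\label{sec3}Anomaly}

Negative increments do not obey (\ref{rise}), and this is the origin of the anomalous exponents. Here we bound them from above. Write $a_r=-\delta_ru$ for the drop of the velocity, and let
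\begin{equation}
 H(r,s)=r^{-1}\av{(a_r-s)_+}.
\end{equation}
For real $a,a'$ and $s,\delta\ge0$ we have
\begin{equation}
 (a-s)_++(a'-s)_+\le(a+a'-s+\delta)_++(-a-\delta)_++(-a'-\delta)_+,
\end{equation}
as one checks according to whether none, one or both of $a,a'$ exceed $s$. Applied to two adjacent drops, this gives
\begin{equation}
 H(r,s)\le H(2r,s-\delta)+r^{-1}\av{(\Omega_r-\delta)_+}. \label{doubling}
\end{equation}

Put $\ell=s^{1/h}$. Since $\av{a_r}=0$, we always have $H(r,0)\le\av{\Omega_r}/r\le Cr^{h-1}$, which is at most $Cs/\ell$ if $r>\ell/2$. For smaller $r$ we iterate (\ref{doubling}) through the scales $r_i=2^ir$ until $\ell/2<r_n\le\ell$. We take $\delta_i=cs(r_i/\ell)^{h/2}$, with $c$ so small that $\sum\delta_i\le s/2$. By (\ref{rise}) with $q=4/h$, the $i$th error is at most
\[
 r_i^{-1}\delta_i^{1-q}\av{\Omega_{r_i}^q}\le Csr_i/\ell^2 .
\]
These errors sum to at most $Cs/\ell$. Therefore
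\begin{equation}
 \av{(a_r-s)_+}\le Crs^{1-1/h}\qquad\text{for all }r,s>0. \label{drop}
\end{equation}
Since $sP(a_r>2s)\le\av{(a_r-s)_+}$, this completes the proof of (i).

For $s\ge1$ and $r\le1$ the tail is smaller. Run the same iteration with $\ell=1$ and any $q\ge4/h$. The errors sum to at most $C_qs^{1-q}$. By periodicity $a_{r_n}(x)=\delta_{1-r_n}u(x+r_n)$, so (\ref{rise}) also gives $H(r_n,s/2)\le C_qs^{1-q}$. Thus $P(a_r>2s)\le C_qrs^{-q}$. Integrating the tail bounds, we find for $r\le1/2$
\begin{equation}
 S_p(r)\le C_p\Bigl(r^{ph}+r\int_{r^h}^1s^{p-1-1/h}ds+r\Bigr).
\end{equation}
Together with (\ref{rise}), this gives all the upper bounds in (iii).

\section{\label{sec4}Local symmetry}

For the lower bounds we must show that drops of size $\ell^h$ arise at each scale $\ell$ and then steepen to the viscous width. In this section we prove that they arise and steepen by a large fixed factor. We use the scaling symmetry and a time dependent Galilean transformation, Ref.~\onlinecite{ivashkevich}.

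The field $\ell^{-h}u(\ell^{1-h}t,\ell x)$ solves (\ref{burgers}) with period $L=1/\ell$, viscosity $\nu\ell^{-1-h}$ and force correlation
\begin{equation}
 \ell^{1-3h}\kappa(\ell x)=\sum_{k=1}^Nd_k^{(\ell)}\cos(2\pi kx/L),\qquad d_k^{(\ell)}\asymp L^{-1}(k/L)^{-3h}. \label{scaled}
\end{equation}
The exponent of the symmetry is thus fixed by the spectrum of the force. Until the end of Sec.~\ref{sec5}, $u$ and $\nu$ denote the rescaled field and viscosity. Estimates (\ref{rise}) and (\ref{drop}) hold for them with unchanged constants. We measure drops by
\begin{equation}
 b_r[u](x)=\int_0^\infty e^{-y}[u(x-ry)-u(x+ry)]dy
 =\frac1r\Bigl[2\phi(x)-\int_{-\infty}^\infty e^{-|y|}\phi(x+ry)dy\Bigr]. \label{b}
\end{equation}
We will show that there are constants $L_0,C_0$ such that, for every sufficiently large $M$ and every $K\ge K_0(M)$,
\begin{equation}
 P\bigl(b_{1/M}[u]\ge K/12\bigr)\ge e^{-C_0K^3}\qquad\text{if }L\ge L_0,\quad N\ge KL,\quad\nu\le1. \label{seed}
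\end{equation}
It is essential that $C_0$ does not depend on $M$. In this section $C$ is independent of $M$ and $K$, and $K\ge M^2$.

\textit{The moving frame.} Let a bar denote convolution with a fixed smooth probability density supported in $[-1,1]$. Define
\begin{equation}
 W(t,x)=\sup_y\frac{|u(t,x+y)-\bar u(t,x)|}{1+|y|}.
\end{equation}
The oscillation of $u$ on an interval of length $r$ is at most $(a_r)_++2\Omega_r$, which has mean at most $Cr^h$. Hence $\av W\le C\sum_{i\ge0}2^{-i}2^{ih}\le C$. Also $|\bar u_x(x+y)|\le CW(x)(1+|y|)$.

Let $\dot X=\bar u(t,X)$, $X(0)=0$. For a constant $\Lambda$, let $E_t(\Lambda)$ be the event $\int_0^t|\bar u_x(t',X(t'))|dt'\le\Lambda$. On this event the Jacobian of the flow is at least $e^{-\Lambda}$. Averaging over the starting point and changing variables, as in the Lagrangian estimates of Ref.~\onlinecite{cdl}, we obtain
\begin{equation}
 \av{\ind_{E_t(\Lambda)}\,g(t,X(t)+y)}\le e^\Lambda\av g \label{change}
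\end{equation}
for every nonnegative field $g$ constructed from $u(t,\cdot)$ in a translation covariant way.

Stop the integral $\int_0^tW(t',X(t'))dt'$ when it reaches $K^{-1/2}$. Until then $E_t(C)$ holds, so by (\ref{change}) the stopped integral at time $2/K$ has mean at most $C/K$. For large $K$ the event
\begin{equation}
 \mathcal G=\Bigl\{\int_0^{2/K}W(t,X(t))dt\le K^{-1/2}\Bigr\}
\end{equation}
therefore has probability at least $1/2$.

\textit{A steepening profile.} Fix a smooth compactly supported function $\psi_0$ with $\psi_0'(y)=-y$ for $|y|\le1$ and $\psi_0''\ge-1$ everywhere. Choose $L_0$ so that its support lies in $(-L_0/2,L_0/2)$, and extend it with period $L$. Put $\psi^*(\tau,y)=\tau\psi_0(y)$ for $0\le\tau\le1$. For $1\le\tau<2$ continue $\psi^*$ as the classical solution of $\psi^*_\tau+(\psi_y^*)^2/2=0$. Then
\begin{equation}
 \psi^*_\tau+\tfrac12(\psi_y^*)^2=G,\qquad G=\bigl(\psi_0+\tfrac12\tau^2\psi_0'^2\bigr)\ind_{\tau\le1}.
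\end{equation}
The method of characteristics gives $|\psi_y^*|\le C$ and $-M\le\psi^*_{yy}\le C$ for $\tau\le T=2-1/M$. It also gives $\psi_y^*=\mp1$ at $y=\pm(2-\tau)$ for $\tau\ge1$.

Suppose that $2-2/M\le\tau\le T$ and $|y|\le1/M$. Then $\psi^*_y(y-y')-\psi_y^*(y+y')$ is at least $-Cy'$ for all $y'\ge0$, and at least $2-Cy'$ for $y'\ge3/M$. For large $M$ it follows that
\begin{equation}
 b_{1/M}[\psi_y^*](y)\ge2e^{-3}-C/M\ge0.09. \label{target}
\end{equation}

Let $G_N$ be the truncation of $G$ to the modes $|k|\le N$, so that $|G_N-G|\le CL/N\le C/K$. Let $\tilde\phi$ have the same initial value and the same noise as $\phi$, with the term $K^2G_N(Kt,x-X(t))dt$ added to (\ref{potential}). Put $\tilde u=\tilde\phi_x$ and write
\[
 \tilde\phi-\phi=K\psi(\tau,y),\qquad \tau=Kt,\qquad y=x-X(t).
\]
The noise cancels in the difference, and
\begin{equation}
 \psi_\tau+w\psi_y+\tfrac12\psi_y^2=\frac\nu K\psi_{yy}+G_N,\qquad
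 w=\frac{u(t,X+y)-\bar u(t,X)}K.
\end{equation}
Here $|w|\le\mu(\tau)(1+|y|)$ with $\mu=W(t,X)/K$. On $\mathcal G$ we have $\int_0^2\mu\,d\tau\le K^{-1/2}$.

The periodic function $z=\psi-\psi^*$ vanishes at $\tau=0$, and for $\tau\le T$
\begin{equation}
 \Bigl|z_\tau+(w+\psi_y^*)z_y+\tfrac12z_y^2-\frac\nu Kz_{yy}\Bigr|
 =\Bigl|G_N-G-w\psi_y^*+\frac\nu K\psi^*_{yy}\Bigr|
 \le C(\mu+K^{-1/2})(1+y^2).
\end{equation}
Let $A(0)=K^{-1/2}$ and $A'=C(1+\mu)A+C(\mu+K^{-1/2})$, with $C$ large. As long as $A\le1$, the functions $\pm A(\tau)(1+y^2)$ are a supersolution and a subsolution. The maximum principle and Gronwall's inequality give, on $\mathcal G$,
\begin{equation}
 |z(\tau,y)|\le CK^{-1/2}(1+y^2),\qquad\tau\le T. \label{close}
\end{equation}
For $|y|\le1/M$, the two forms of (\ref{b}) give $|b_{1/M}[u](X+y)|\le CK\mu$ and $|b_{1/M}[z_y](y)|\le CMK^{-1/2}$. Moreover $\mu\le K^{-1/4}$ except on a set of $\tau$ of measure at most $K^{-1/4}$. We combine these facts with (\ref{target}). For $K\ge K_0(M)$, on $\mathcal G$,
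\begin{equation}
 b_{1/M}[\tilde u](t,X+y)\ge K/12\quad\text{on a subset of $\{\tau\le T,\ |y|\le1\}$ of area at least }M^{-2}. \label{area}
\end{equation}

Let $\tilde X$ be constructed from $\tilde u$ as $X$ was from $u$, and put $Y=\tilde X-X$. Then
\[
 dY/d\tau=K^{-1}[\bar u(t,X+Y)-\bar u(t,X)]+\bar\psi_y(\tau,Y).
\]
By (\ref{close}), both $|dY/d\tau|$ and $K^{-1}|\partial_x\bar{\tilde u}(t,\tilde X)|$ are at most $C\mu(1+|Y|)+C+CK^{-1/2}(1+Y^2)$. Hence there is a constant $\Lambda$ such that, on $\mathcal G$ and for large $K$, we have $|Y|\le\Lambda$ and $\tilde u$ satisfies the condition $E_t(\Lambda)$ for all $t\le T/K$.

\textit{The cost of the profile.} Define the functional
\begin{equation}
 \mathcal A[u]=\int_0^Td\tau\int_{|y|\le\Lambda+1}dy\;\ind_{E_t(\Lambda)}\,
 \ind\{b_{1/M}[u](t,X(t)+y)\ge K/12\},\qquad t=\tau/K.
\end{equation}
By (\ref{change}) and stationarity, $\av{\mathcal A[u]}\le CP(b_{1/M}\ge K/12)$. By (\ref{area}) and the preceding paragraph, $\mathcal A[\tilde u]\ge M^{-2}$ on $\mathcal G$.

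The added force amounts to an adapted drift $\gamma_0(t)$ of the vector $B$ of Brownian motions. By (\ref{scaled}) and Parseval's identity,
\begin{equation}
 \int|\gamma_0|^2dt\le CK^3\sup_\tau\int_0^L(G_y^2+G_{yyy}^2)dy\le CK^3.
\end{equation}
Let $Z=\exp(-\int\gamma_0\cdot dB-\frac12\int|\gamma_0|^2dt)$, so that $\av{Z^{-1}}\le e^{CK^3}$. By Girsanov's theorem, $\tilde u$ has under the weight $Z$ the law of $u$. The Cauchy--Schwarz inequality now gives
\begin{equation}
 \av{\mathcal A[u]}=\av{Z\mathcal A[\tilde u]}\ge M^{-2}\av{Z\ind_{\mathcal G}}
 \ge\frac{P(\mathcal G)^2}{M^2\av{Z^{-1}}}\ge\frac{e^{-CK^3}}{4M^2}.
\end{equation}
Since $K\ge M^2$, this proves (\ref{seed}).

\section{\label{sec5}Shocks}

In this section we carry the bound (\ref{seed}) from the scale $1/M$ down to the viscous scale. The tool is a quantity which is independent of $r$ for an isolated jump. We show that in the stationary state it can lose only a little as $r$ decreases.

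Put $U=K/24$, and assume $U\ge4$, $U/2\le\sigma\le U$ and $r\le1$. Fix a smooth function $\Gamma$ with $\Gamma(z)=0$ for $z\le0$, $\Gamma'(z)=1$ for $z\ge1$ and $0\le\Gamma''\le2$. With $b=b_r[u]$, define
\begin{equation}
 \gamma(b)=\Gamma(b-\sigma),\qquad
 \omega(b)=\frac{b\gamma'-\gamma}{b^2},\qquad
 I(r,\sigma)=\frac{\av{\gamma(b)}}r.
\end{equation}
The functions $\gamma,\omega$ vanish for $b\le U/2$. Since $b\gamma'-\gamma=\int_0^bz\gamma''(z)dz$, we have $0\le\omega\le2U\gamma'/b^2$. Until $M$ and $U$ are fixed below, the constants do not depend on them or on $\sigma$.

\textit{Two balance relations.} Let $g_L(y)=u(x-ry)-u(x)$ and $g_R(y)=u(x)-u(x+ry)$ be the drops to the left and to the right of $x$. For $i=L,R$ put
\begin{equation}
 \alpha_i=\int_0^\infty e^{-y}g_i\,dy,\qquad
 \beta_i=\int_0^\infty e^{-y}(y-1)g_i\,dy,\qquad
 q_i=\int_0^\infty e^{-y}g_i^2\,dy.
\end{equation}
The Cauchy--Schwarz inequality gives $\beta_i^2\le q_i$. Integration by parts in $y$ gives
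\begin{equation}
 b=\alpha_L+\alpha_R,\qquad rb_x=\alpha_R-\alpha_L,\qquad
 r\partial_rb=\beta_L+\beta_R=b-r\partial_x(\beta_L-\beta_R). \label{calculus}
\end{equation}
For any homogeneous field $J$, the relation $\av{\partial_x(J\gamma/b)}=0$ can be written as
\begin{equation}
 -\av{\gamma'J_x}=\av{\omega\,(Jb_x-bJ_x)}. \label{parts}
\end{equation}

First take $J=\beta_L-\beta_R$. By (\ref{calculus}), $r(Jb_x-bJ_x)=2(\alpha_L\beta_R+\alpha_R\beta_L)-b^2$ and $r\partial_r\av\gamma=\av{b\gamma'}-r\av{\gamma'J_x}$. Hence
\begin{equation}
 r^2\partial_rI=2\av{\omega\,(\alpha_L\beta_R+\alpha_R\beta_L)}. \label{dilation}
\end{equation}

Next take $J=b_r[u^2/2]=ub+(q_L-q_R)/2$. Then $rJ_x=u(\alpha_R-\alpha_L)-(q_L+q_R)/2$, so that $r(Jb_x-bJ_x)=\alpha_Lq_R+\alpha_Rq_L$. The Burgers equation gives $b_t+J_x=\nu b_{xx}+b_r[f]$. The mean $\av{\gamma(b)}$ is constant in time, and its It\^o correction is nonnegative. Thus $-\av{\gamma'J_x}\le\nu\av{\gamma''b_x^2}$, that is,
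\begin{equation}
 \av{\omega\,(\alpha_Lq_R+\alpha_Rq_L)}\le\frac\nu r\av{\gamma''(\alpha_R-\alpha_L)^2}. \label{balance}
\end{equation}
This is a relation of K\'arm\'an--Howarth type, restricted to large drops.

Let $n=(\alpha_L)_-+(\alpha_R)_-$, so that $|\alpha_L|+|\alpha_R|=b+2n$. For any $0<\epsilon\le1$ we have $2|\beta_i|\le U\epsilon+q_i/(U\epsilon)$. We insert this in (\ref{dilation}), write $|\alpha_i|=\alpha_i+2(\alpha_i)_-$ and use (\ref{balance}). The result is
\begin{equation}
 r^2\partial_rI\le\av Q+\frac{\nu}{rU\epsilon}\av{\gamma''(b+2n)^2},\qquad
 Q=\omega\Bigl[U\epsilon(b+2n)+\frac{2n(q_L+q_R)}{U\epsilon}\Bigr]. \label{combined}
\end{equation}

\textit{The error terms.} The field $n$ is controlled by the rises of $u$. Define
\begin{equation}
 \rho(x)=\frac1U\Bigl[n(x)+\Bigl(\int_{-\infty}^\infty e^{-|y|}n(x+ry)^2dy\Bigr)^{1/2}\Bigr].
\end{equation}
By (\ref{rise}) and Minkowski's inequality,
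\begin{equation}
 \|\rho\|_p\le Cp^{1/3}r^h/U,\qquad P(\rho>\epsilon^2)\le C\exp(-cU^3\epsilon^6r^{-3h}). \label{rho}
\end{equation}
By (\ref{drop}) and Jensen's inequality, $\av{(b-s)_+}\le Crs^{1-1/h}$ for all $s>0$. Hence $P(b>1)\le Cr$, and $\av{b_+^p}\le C_p$ for $p<1/h$. Also $\av{\rho^2\ind_{\rho>1}}\le\av{\rho^{2/h}}\le Cr$. Since $\gamma''$ vanishes unless $1<b\le2U$, the viscous term in (\ref{combined}) is at most $CU\nu/\epsilon$.

To bound $Q$ we use the identities $(1-r\partial_x)(q_R-\alpha_R^2)=\alpha_R^2$ and $(1+r\partial_x)(q_L-\alpha_L^2)=\alpha_L^2$. They follow by differentiation, and are of the kind known for differential filters, Ref.~\onlinecite{germano}. Their periodic solutions are
\begin{equation}
 q_{R,L}(x)=\alpha_{R,L}(x)^2+\int_0^\infty e^{-y}\alpha_{R,L}(x\pm ry)^2dy. \label{variance}
\end{equation}
Write $b^{(y)}=b(x+ry)$. From $|rb_x|\le b+2n$ and Gronwall's inequality, $b^{(y)}\le e^{|y|}(b+2U\rho)$. We insert $|\alpha_i|\le b_++2n$ in (\ref{variance}). At points where $b\ge U/2$ this gives
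\begin{equation}
 \frac{q_L+q_R}{b^2}\le C(1+\rho)^2(1+\Xi),\qquad
 \Xi=\int_{-\infty}^\infty e^{-|y|}\,\ind_{b^{(y)}>2U}\,\min\bigl\{(b^{(y)}/U)^2,e^{2|y|}\bigr\}dy.
\end{equation}
Consequently
\begin{equation}
 Q\le CU\gamma'\,(\epsilon+\rho/\epsilon)(1+\rho)^2(1+\Xi). \label{Q}
\end{equation}

We need two bounds on $\Xi$. For $z\ge0$ we have $\int_0^\infty\min(z^2e^{-y},e^y)dy\le2z$, and for $b>2U$ we have $\gamma(b)\ge b/4$. By homogeneity it follows that
\begin{equation}
 \av\Xi\le16\av\gamma/U. \label{Xi}
\end{equation}
Next fix $1<\vartheta\le2$ with $\vartheta^2<1/h$. Since $\min(z^2,e^{2|y|})\le z^\vartheta e^{(2-\vartheta)|y|}$, Minkowski's inequality gives $\|\Xi\|_\vartheta\le C\|b_+^\vartheta\|_\vartheta\le C$.

By (\ref{Q}) and (\ref{Xi}), the event $\rho\le\epsilon^2$ contributes at most $C\epsilon(U\av{\gamma'}+\av\gamma)$ to $\av Q$. On its complement $Q\le C(U/\epsilon)(1+\rho)^3(1+\Xi)$, and we use H\"older's inequality, the bound on $\|\Xi\|_\vartheta$ and (\ref{rho}). Since $\av{\gamma'}=-r\partial_\sigma I$, we arrive at
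\begin{equation}
 r\partial_rI\le C_1\epsilon\,(I-U\partial_\sigma I)
 +\frac{CU}{\epsilon r}\Bigl[\exp(-cU^3\epsilon^6r^{-3h})+\nu\Bigr]. \label{flow}
\end{equation}

\textit{Integration over the scales.} For $r_1\le r\le1/M$ choose
\begin{equation}
 \epsilon(r)=r^{h/4}+(\nu/r)^{1/2},\qquad
 \sigma(r)=U-C_1U\int_r^{1/M}\epsilon(r')\frac{dr'}{r'}.
\end{equation}
If $M$ and $r_1/\nu$ are large enough, then $\epsilon\le1$ and $C_1\int_{r_1}^{1/M}\epsilon\,dr/r\le1/2$, so that $U/2\le\sigma(r)\le U$. Along the curve $\sigma(r)$ the term $\partial_\sigma I$ in (\ref{flow}) cancels. Moreover $\epsilon^6r^{-3h}\ge r^{-3h/2}$ and $\nu/(\epsilon r)\le(\nu/r)^{1/2}$. Gronwall's inequality gives
\begin{equation}
 I(1/M,U)\le2I(r_1,\sigma(r_1))+C\exp(-c_1U^3M^{3h/2})+CU(\nu/r_1)^{1/2}. \label{integrated}
\end{equation}
By (\ref{seed}), the left side is at least $e^{-C_2U^3}$, where $C_2=24^3C_0$.

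We now fix the constants in order. First take $M$ so large that $c_1M^{3h/2}\ge2C_2$. Then take $U$ so large that (\ref{seed}) applies and the second term on the right of (\ref{integrated}) is at most $e^{-C_2U^3}/4$. Finally take $C_3$ so large that the last term has the same bound when $r_1\ge C_3\nu$. Since $\gamma(b)\le(b-1)_+$, we conclude that
\begin{equation}
 \av{(b_r-1)_+}\ge cr\qquad\text{for }C_3\nu\le r\le1/M,\quad L\ge L_0,\quad N\ge KL. \label{blower}
\end{equation}

\textit{Return to the increments.} Apply (\ref{blower}) at the scale $r'=r/(2R)$, where $R$ is a large constant. By (\ref{b}) and Jensen's inequality,
\[
 cr'\le\int_0^\infty e^{-y}\av{(a_{2r'y}-1)_+}dy .
\]
By (\ref{drop}), the range $y>R$ contributes at most $Cr'(1+R)e^{-R}$, which is less than $cr'/2$ for large $R$. Hence there is $r''\le r$ with $\av{(a_{r''}-1)_+}\ge cr$. Now $a_r\ge a_{r''}-\Omega_r$, and $\av{(\Omega_r-1/2)_+}\le Cr^2$ by (\ref{rise}). For $C\nu\le r\le c$ and any $s_1\ge1$ we therefore have
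\begin{equation}
 cr\le\av{(a_r-\tfrac12)_+}\le s_1P(a_r>\tfrac12)+Crs_1^{1-1/h}.
\end{equation}
Taking $s_1$ to be a large constant gives $P(a_r>1/2)\ge cr$.

We return to the original units and choose $\ell=(2s)^{1/h}$. The last bound becomes $P(\delta_ru<-s)\ge cr/\ell$. Its conditions become
\begin{equation}
 C\nu\ell^{-1-h}\le r/\ell\le c,\qquad\ell\le1/L_0,\qquad N\ell\ge K,
\end{equation}
and these follow from the hypothesis of (ii). This proves (ii).

If $r\ge\eta$, then $\nu/r\le r^h$ and $N^{-h}\le r^h$. So for small $r\ge\eta$ part (ii) gives
\begin{equation}
 S_p(r)\ge cpr\int_{Cr^h}^{c}s^{p-1-1/h}ds,
\end{equation}
which is the lower bound on $S_p$ in each of the three cases of (\ref{main}). Finally, $\av{(\delta_ru)_+}=S_1(r)/2\ge cr^h$, while $\av{(\delta_ru)_+^2}\le Cr^{2h}$. The Paley--Zygmund inequality gives $P(\delta_ru>cr^h)\ge c$, and hence the lower bound for positive increments. The theorem is proved.

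\section{\label{sec6}Conclusions}

The scaling symmetry with exponent $h$ governs the positive increments at all orders, and the absolute increments below the order $1/h$. At that order it is broken by a logarithm, and above it by a power. The exponents are $\zeta_p=\min(ph,1)$ for every $0<h<1$. In particular, the value $\zeta_4=h+2/3$ proposed for $2/9<h<1/3$ in Ref.~\onlinecite{hj} cannot be the asymptotic exponent.

For $h<1/2$ the theorem also determines the energy spectrum. We have $S_2(r)=4\sum_j\av{|\hat u_j|^2}\sin^2\pi jr$. Averaging the upper bound over $0<r<1/(2k)$ gives $\sum_{|j|\ge k}\av{|\hat u_j|^2}\le Ck^{-2h}$. The modes outside $k/R\le|j|\le Rk$ thus contribute at most $C(R^{-2h}+R^{2h-2})k^{-2h}$ to $S_2(1/k)$. For a large constant $R$, the lower bound on $S_2$ then gives
\begin{equation}
 \frac1k\sum_{k/R\le|j|\le Rk}\av{|\hat u_j|^2}\asymp k^{-1-2h},\qquad C\le k\le1/\eta.
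\end{equation}
For $h=1/3$ this is Kolmogorov's $k^{-5/3}$ law in band-averaged form. In that case we have also obtained $\av{(\delta_ru)_+^3}\asymp r$ and the $s^{-3}$ tail of the drops. These are the two properties on which Ref.~\onlinecite{mitra} based its explanation of the apparent multiscaling.

Our statements are two-sided bounds. They imply that in the inertial range the laws of $r^{-h}\delta_ru$ are tight, and that every limit law as $r\to0$ gives to $(-\infty,-z)$ a mass comparable to $z^{-1/h}$ for large $z$. We have not proved that this limit law is unique, which is what exact self-similarity in distribution would require.

\end{document}
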